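\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{strat}[equation]{Strategy}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
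\newcommand{\TC}{\mathrm{TC}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}

\title{Rigidity of the $E(n)$-local and $K(n)$-local stable homotopy categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $E(n)$-local and $K(n)$-local stable homotopy categories have unique enhancements if $p=2$ or $2p-2<n^2+n$, and unique symmetric monoidal enhancements if $p\leqslant 3$ or $2p-2\leqslant n^2+n$. Exotic models are known to exist for $2p-2>n^2+n$, so this decides rigidity except when $p$ is odd and $2p-2=n^2+n$.
\end{abstract}

\maketitle

\section{Introduction}

Passing from a stable $\infty$-category to its triangulated homotopy category discards the mapping spectra and all higher coherences. When the $\infty$-category can nevertheless be recovered, it is called \emph{rigid}. Otherwise the homotopy category has an \emph{exotic} model. If a tensor product is present, one may allow it to be used in the recovery, which leads to the notion of \emph{tensor-triangular rigidity}, or tt-rigidity. We recall the definitions in Section~\ref{sec:forms}.

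Schwede proved that the category $\Sp$ of spectra is rigid \cite{Sch07}. For its chromatic localizations $L_n\Sp$ and $L_{K(n)}\Sp$ the answer depends on the height $n$ and the prime $p$. Patchkoria and Pstr\k{a}gowski, proving a conjecture of Franke, constructed an algebraic exotic model for $2p-2>n^2+n$ \cite{PP}, and Barkan showed that it is also a tensor-triangular model for $2p-2>n^2+3n$ \cite{Bar}. In the other direction, Roitzheim and Ishak proved that $L_1\Sp$ and $L_{K(1)}\Sp$ are rigid at $p=2$ \cite{Roi,Ish}. To our knowledge these are the only cases of positive height in which either kind of rigidity has been established.

Balchin, Roitzheim and Williamson \cite{BRW} showed that $L_n\Sp$ is strongly tt-rigid provided that $L_{K(i)}\Sp$ is unitally tt-rigid for all $1\leqslant i\leqslant n$. We prove an unconditional result. It contains theirs (see Remark~\ref{rem:brw}), and in almost all cases it does not need the tensor product.

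\begin{thm*}[Theorem~\ref{main}]
Let $n\geqslant1$, and let $\C$ be $L_n\Sp$ or $L_{K(n)}\Sp$ at the prime $p$.
\begin{enumerate}[label=(\roman*)]
\item If $p=2$ or $2p-2<n^2+n$, then $\C$ is rigid.
\item If $p\leqslant3$ or $2p-2\leqslant n^2+n$, then $\C$ is strongly tt-rigid.
\end{enumerate}
\end{thm*}

Thus Franke's bound is optimal, up to the case of equality, and tt-rigidity holds wherever no exotic model was known. Table~\ref{table} shows the resulting picture. The classification is not complete: we do not decide rigidity when $p$ is odd and $2p-2=n^2+n$, the first case being $(n,p)=(3,7)$, nor tt-rigidity in the third row, the first open case being $(2,5)$.

\begin{table}[h]
\begin{tabular}{l|c|c}
range & rigid & tt-rigid\\ \hline
$p=2$ or $2p-2<n^2+n$ & \textbf{yes} & \textbf{yes}\\
$p$ odd and $2p-2=n^2+n$ & open & \textbf{yes}\\
$n^2+n<2p-2\leqslant n^2+3n$ & no \cite{PP} & \textbf{yes} if $p=3$, otherwise open\\
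$n^2+3n<2p-2$ & no \cite{PP} & no \cite{Bar}
\end{tabular}
\medskip
\caption{Rigidity of $L_n\Sp$ and $L_{K(n)}\Sp$. Bold entries are proved here.}\label{table}
\end{table}

The proof follows the outline of Schwede's \cite{Sch07}, used by Roitzheim at height one \cite{Roi}. One shows that a model in which the element $\alpha_1$ acts nontrivially is the standard one, and that the triangulation forces $\alpha_1$ to act nontrivially. We do the first step at all heights by an argument with Morava $E$-theory, which requires no computation of homotopy groups. For the second, we adapt Schwede's coherent actions of Moore spaces and his notion of $p$-order \cite{Sch07,Sch12}. We find that the triangulation determines the product of $\alpha_1$ with $\chi^{p-2}$, where $\chi\in\Ext^2$ is the obstruction to lifting a mod $p$ module. The bound $n^2+n$ then comes from constructing modules on which $\chi^{p-2}$ is nonzero in nearly the top cohomological degree. We obtain these from the cyclotomic trace.

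\subsection*{Conventions}
Everything is $p$-local, and $q=2p-2$. We write $\hom(X,Y)$ for mapping spectra and $[X,Y]_*$ for their homotopy groups. The symbol $\otimes$ also denotes the action of $\Sp$ on a presentable stable $\infty$-category, and $X/p=S^0/p\otimes X$. The element $\alpha_1\in\pi_{q-1}S^0$ is a generator; it is $\eta$ if $p=2$. The sign $\doteq$ means equality up to a unit of $\Z_{(p)}$. A \emph{tt-equivalence} is a triangulated equivalence with a symmetric monoidal structure compatible with suspension.

\section{Forms of rigidity}\label{sec:forms}

In this section we fix terminology and record the known exotic models.

\begin{defn}[{\cite[\S2]{BRW}}]
A presentable stable $\infty$-category $\C$ is \emph{rigid} if $\C\simeq\D$ for every presentable stable $\D$ which admits a triangulated equivalence $\Phi\colon h\C\to h\D$. A closed symmetric monoidal $\C$ is \emph{tt-rigid} if this holds whenever $\D$ is closed symmetric monoidal and $\Phi$ is a tt-equivalence. It is \emph{unitally}, respectively \emph{strongly}, tt-rigid if the equivalence $\C\simeq\D$ can moreover be chosen to preserve the unit, respectively to be symmetric monoidal.
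\end{defn}

\begin{ex}\label{ex:exotic}
Let $n\geqslant 1$. Franke's category $\mathrm{Fr}_n$ is $\Z$-linear, so it is not equivalent to $L_n\Sp$. If $r=2p-2-n^2-n$ is positive, the two have equivalent homotopy $r$-categories \cite{PP}. As $r$ is even, we have $r\geqslant2$. Pushout squares are detected in the homotopy $2$-category, because $\pi_0$ of a pullback of spaces depends only on their $1$-truncations. Hence $hL_n\Sp\simeq h\mathrm{Fr}_n$ as triangulated categories. For $2p-2>n^2+3n$ there is a tt-equivalence \cite{Bar}. Restricting to $K(n)$-local objects, as in \cite[\S3.3]{BRW}, gives $\Z$-linear exotic models of $L_{K(n)}\Sp$ in the same ranges.
\end{ex}

\begin{rem}\label{rem:brw}
By Example~\ref{ex:exotic}, $L_{K(1)}\Sp$ is not tt-rigid for $p\geqslant5$. So the hypothesis in the theorem of \cite{BRW} quoted above can hold only for $p\leqslant3$. At those primes Theorem~\ref{main} establishes both the hypothesis and the conclusion for every $n$.
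\end{rem}

\section{Detecting $\alpha_1$ via Moore spectra}

The element $\alpha_1$ acts on every object of a presentable stable $\infty$-category, but a triangulated equivalence need not respect this action. In this section we isolate a part of the action which it must respect. We prove a general formula in Section~\ref{sec:formula} and translate it into homological algebra in Section~\ref{sec:even}. In Section~\ref{sec:nolift} we construct the modules to which it will be applied.

\subsection{The general formula}\label{sec:formula}
Let $\D$ be a presentable stable $\infty$-category.

\begin{defn}
A \emph{Moore tower} of length $k$ in $h\D$ consists of objects $K_0,\dots,K_k$, the object $Y_0=K_0/p$, and distinguished triangles
\[\Sigma^{-1}K_j/p\to Y_{j-1}\to Y_j\to K_j/p\qquad(1\leqslant j\leqslant k)\]
such that $[K_j,Y_{j-1}]=0$.
\end{defn}

The vanishing condition says that the first map of the triangle is determined by its restriction $f_j\colon\Sigma^{-1}K_j\to Y_{j-1}$. Let $\rho_j\colon Y_j\to K_j/p\to\Sigma K_j$ be the projection, and put $b_j=\Sigma(\rho_{j-1}f_j)\colon K_j\to\Sigma^2K_{j-1}$. Write $Y=Y_k$, $\rho=\rho_k$ and $\beta=b_1\cdots b_k$, and let $i\colon K_0\to Y$ be the inclusion. We define $\theta$ as the composite
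\[\theta\colon\ \Sigma^{q-2-2k}Y\xrightarrow{\ \rho\ }\Sigma^{q-1-2k}K_k\xrightarrow{\ \alpha_1\ }\Sigma^{-2k}K_k\xrightarrow{\ \beta\ }K_0\xrightarrow{\ i\ }Y.\]
For odd $p$, let $m$ be the unique unital multiplication on $S^0/p$. It is commutative.

\begin{prop}\label{formula}
Consider a Moore tower of length $k$.
\begin{enumerate}[label=(\roman*)]
\item If $k=p-2$, then $p\cdot\id_Y\doteq\theta$.
\item If $k=p-3$ and $[\Sigma Y,Y]=0$, then $Y$ has a unique unital action $\mu\colon S^0/p\otimes Y\to Y$, and
\[\mu(m\otimes1)-\mu(1\otimes\mu)\doteq\big(S^0/p\otimes S^0/p\otimes Y\to\Sigma^2Y\xrightarrow{\ \theta\ }Y\big).\]
\end{enumerate}
\end{prop}

For $k=0$ these are the classical facts that $2\neq0$ on $S^0/2$ and that $S^0/3$ is not associative. Barkan used the latter to show that $hL_1\Sp$ is not tt-equivalent to $h\mathrm{Fr}_1$ at $p=3$ \cite{Bar}.

\begin{proof}
We use increasingly filtered objects indexed by $\mathbb{N}$, and write $(j)$ for a shift of filtration or weight. Let $B$ be the filtered $\mathbb{E}_2$-ring obtained from $S^0$ by coning off $p\colon S^0(1)\to S^0$. Then $B_0=S^0$ and $B_1=S^0/p$, and $\Gamma=\gr B$ is the free $\mathbb{E}_2$-algebra on $S^1(1)$. By Cohen's computation of its homology \cite[Part III]{CLM},
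\[\Gamma_1=S^1,\qquad\Gamma_j=0\ \text{ for }1<j<p,\qquad\Gamma_p=S^q/p,\]
and $\Gamma_j$ is $(q+1)$-connective for $j>p$. The colimit of $B$ is $H\F_p$ by the Hopkins--Mahowald theorem \cite{AB}, so $\pi_{q-1}B_p=0$. Let $\iota\colon S^q\to\Gamma_p$ be the bottom cell. Since $\pi_{q-1}(S^0/p)$ is generated by $\alpha_1$, it follows that
\begin{equation}\label{eq:attach}
\big(S^{q-1}\xrightarrow{\ \iota\ }\Sigma^{-1}\Gamma_p\to B_{p-1}\simeq S^0/p\big)\doteq\alpha_1.
\end{equation}

We first treat a tower of length $p-2$. We build filtered $B$-modules $Z^j$ in $\D$ with $Z^j_{j+1}\simeq Y_j$. Put $Z^0=B\otimes K_0$, and let $Z^j$ be the cofibre of the map $B(j)\otimes\Sigma^{-1}K_j\to Z^{j-1}$ adjoint to $f_j$. The module $\gr Z^{j-1}$ is built from the $\Gamma(l)\otimes K_l$ with $l<j$, so it vanishes in weights $j+1,\dots,p-1$. Hence $Z^j_{j+1}$ is the cofibre of an extension of $f_j$ over $\Sigma^{-1}K_j/p$, which is $Y_j$. The projection to $\gr_{j+1}Z^j=\Sigma K_j$ is $\rho_j$. Moreover $Z^0\to Z^j$ induces an equivalence $\Gamma_p\otimes K_0\simeq\gr_pZ^j$.

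The action of $\Gamma_1$ on $\gr Z^{p-2}$, from weight $p-1$ to weight $p$, is a map $y\colon\Sigma^2K_{p-2}\to\Gamma_p\otimes K_0$. We claim that
\begin{equation}\label{eq:y}
y\doteq\iota\otimes\beta.
\end{equation}
To see this, define graded $\Gamma$-modules by $U^0=\Gamma$ and $U^j=\cofib(\Gamma(j)\otimes U^{j-1}_j\to U^{j-1})$. Their colimit is the augmentation module $S^0$. The bar construction $S^0\otimes_\Gamma S^0$ is the free $\mathbb{E}_1$-algebra on $S^2(1)$ \cite[\S5.2]{HA}, so $U^{j-1}_j\simeq S^{2j-1}$ for all $j\geqslant1$. For $1\leqslant j\leqslant p-2$ we have, as above, $U^j_{j+1}\simeq\Gamma_1\otimes\Sigma U^{j-1}_j$ and $U^j_p\simeq\Gamma_p$. The action map $S^q\simeq\Gamma_1\otimes U^{p-2}_{p-1}\to\Gamma_p$ has cofibre $U^{p-1}_p\simeq S^{q+1}$, so it is a unit multiple of $\iota$.

Now construct module maps $\gr Z^j\to U^j\otimes K_0$ which are $\pm b_1\cdots b_j$ in weight $j+1$ and the identity in weight $p$. Start with the identity for $j=0$. Given the map for $j-1$, the attaching map of $K_j$ is sent to $\pm b_1\cdots b_j\colon\Sigma^{-1}K_j\to U^{j-1}_j\otimes K_0$. It therefore factors through the attaching map of $U^j\otimes K_0$, and we pass to cofibres. The case $j=p-2$ proves \eqref{eq:y}.

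For any filtered $B$-module $Z$, the action gives a natural map of cofibre sequences
\begin{equation}\label{eq:ladder}
\big(Z_{p-1}\to B_1\otimes Z_{p-1}\to\Sigma Z_{p-1}\big)\longrightarrow\big(Z_{p-1}\to Z_p\to\gr_pZ\big).
\end{equation}
It is the identity on the first term. On the third term it is $\gamma_Z\colon\Sigma Z_{p-1}\to\Sigma\gr_{p-1}Z\to\gr_pZ$. Comparing connecting maps, $p\cdot\id$ on $Z_{p-1}$ is the composite of $\Sigma^{-1}\gamma_Z$ with $\Sigma^{-1}\gr_pZ\to Z_{p-1}$. For $Z=Z^{p-2}$, equations \eqref{eq:attach} and \eqref{eq:y} now give (i).

For (ii), put $Z=Z^{p-3}$, so that $Y=Z_{p-2}\simeq Z_{p-1}$. The action of $B_1$ gives a unital action $\mu$ on $Y$, which is unique since $[\Sigma Y,Y]=0$. Extend the tower by $K_{p-2}=\Sigma Y$ and $f_{p-2}=\id$, so that $b_{p-2}=\Sigma\rho$. We obtain a cofibre sequence $F\to Z\to Z^{p-2}$ with $F=B(p-2)\otimes Y$, whose first map is $\mu$ in filtration $p-1$.

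In \eqref{eq:ladder}, a nullhomotopy of $\gamma$ lifts the middle map to a unital action on the term of filtration $p-1$. The vanishing of $\gr_pF$ gives one for $F$, with action $m\otimes1$. The vanishing of $\gr_{p-1}Z$ gives one for $Z$, with action $\mu$. Thus $\mu(m\otimes1)$ and $\mu(1\otimes\mu)$ come from two nullhomotopies of the same map $\Sigma F_{p-1}\to\gr_pZ$. Up to sign, the difference of these nullhomotopies is induced by the action of $\Gamma_1$ on the cofibre. That is, it is the composite
\[\Sigma F_{p-1}\to\Sigma\gr_{p-1}F\simeq\gr_{p-1}Z^{p-2}\xrightarrow{\ y\ }\Sigma^{-1}\gr_pZ^{p-2}\simeq\Sigma^{-1}\gr_pZ.\]
Composing with $\Sigma^{-1}\gr_pZ\to Y$ and using \eqref{eq:attach} and \eqref{eq:y} gives (ii).
\end{proof}

\subsection{Objects with even endomorphisms}\label{sec:even}
Let $P\in\D$, put $A=\hom(P,P)$, and suppose that $R_*=\pi_*A$ is even and torsion-free. The $q$-skeleton of $BP$ is $C\alpha_1$, and $v_1$ lifts to an element of $\pi_qC\alpha_1$ whose degree on the top cell is a unit times $p$. There is an extension of $R_*$-bimodules
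\begin{equation}\label{eq:bimod}
0\to R_*\to\pi_*(C\alpha_1\otimes A)\to R_{*-q}\to0.
\end{equation}
Choose $\tau\in\pi_q(C\alpha_1\otimes A)$ with $v_1+p\tau\in R_q$. Then $\partial(a)=\tau a-a\tau$ defines a derivation of $R_*$ of degree $q$, which classifies \eqref{eq:bimod} up to a unit. It satisfies
\begin{equation}\label{eq:der}
p\,\partial(a)=[v_1+p\tau,a].
\end{equation}
Another choice of $\tau$ changes $\partial$ by an inner derivation.

Assume now that $R_*$ is $p$-complete, is concentrated in degrees divisible by $q$, and has a unit of degree $q$. Write $\bar R_*=R_*/p$. Let $M$ be a right $\bar R_0$-module with a resolution $(F,d)$ by finitely generated free modules. Lift $d$ to matrices $\tilde d$ over $R_0$ and write $\tilde d^2=p\tilde\chi$. The reduction $\chi$ of $\tilde\chi$ is a chain map, the Eisenbud operator \cite{Eis}. Applying $\partial$ to the entries of $d$ gives another chain map, up to sign. For fixed $k$ we obtain a class
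\[\omega_\partial(M)=[\chi^k\circ\partial(d)]\in\Ext^{2k+1}_{\bar R_0}(M,M\otimes_{\bar R_0}\bar R_q),\]
which is independent of the choices.

\begin{prop}\label{invariance}
Let $\Phi\colon h\C\to h\D$ be a triangulated equivalence and let $P\in\C$ satisfy the assumptions above. Let $\partial$ and $\partial'$ be the derivations of $R_*$ defined by $P$ and $\Phi P$. Suppose that $k=p-2$, or that $k=p-3$ and $\Phi$ is a tt-equivalence. If $M$ has a resolution $F$ of length $2k+1$, then $\omega_{\partial'}(M)\doteq\omega_\partial(M)$.
\end{prop}

\begin{proof}
In this proof, homotopy means $[P,-]_*$, with degrees read modulo $q$. Realize $\tilde d_l$ by maps $P_l\to P_{l-1}$ between finite sums of copies of $P$. Put $M_l=\coker d_{l+1}$, so that $M_0=M$ and $M_{2k+2}=0$. For $0\leqslant j\leqslant k$ let
\[K_j=\Sigma^{2j}\cofib(P_{2j+1}\to P_{2j}).\]
Then $K_j$ has cells in dimensions $2j$ and $2j+1\leqslant q-1$. The homotopy of $K_j/p$ is $M_{2j}$ in degree $2j$ and $M_{2j+2}$ in degree $2j+1$.

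We construct a Moore tower in which the homotopy of $Y_j$ is $M$ in degree $0$ and $M_{2j+2}$ in degree $2j+1$. Given $Y_{j-1}$, we have $[K_j,Y_{j-1}]=0$ for degree reasons. The surjection $F_{2j}\to M_{2j}$ defines a unique map $f_j\colon\Sigma^{-1}K_j\to Y_{j-1}$, and $pf_j=0$. The extension of $f_j$ over $\Sigma^{-1}K_j/p$ is bijective on homotopy in degree $2j-1$, so its cofibre $Y_j$ is as required. On the lowest homotopy group, $b_j$ applies $d_{2j}$ and then the Bockstein of $K_{j-1}$. It is therefore given by $\pm\tilde d_{2j-1}\tilde d_{2j}/p=\pm\tilde\chi$.

The homotopy of $Y=Y_k$ is $M$, in degree $0$. Put $r=q-1-2k$. The defining triangle of $K_k$ gives
\[[\Sigma^rK_k,Y]=\Ext^{2k+1}_{\bar R_0}(M,M\otimes_{\bar R_0}\bar R_q).\]
Since $\tilde d_{2k+1}$ is injective, the action of $\alpha_1$ on $K_k$ is classified by the homotopy of $C\alpha_1\otimes K_k$. This is the tensor product of the homotopy of $K_k$ with \eqref{eq:bimod}, so the action is represented by a unit multiple of $\partial(\tilde d_{2k+1})$. Hence $i\beta\alpha_1\doteq\omega_\partial(M)$. The image of the tower under $\Phi$ is a Moore tower in $h\D$, for which $i\beta\alpha_1\doteq\omega_{\partial'}(M)$.

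Next, $\rho^*\colon[\Sigma^rK_k,Y]\to[\Sigma^{r-1}Y,Y]$ is injective. Indeed, let $Y'$ be the fibre of $\rho$. There is a triangle $Y_{k-1}\to Y'\to K_k$, with $Y_{-1}=0$, and the composite $K_k\to Y'\to K_k$ is $\pm p$. The cells of $\Sigma^rY_{k-1}$ lie in dimensions between $1$ and $q-1$, so every map $\Sigma^rY'\to Y$ factors through $\Sigma^rK_k$. The kernel of $\rho^*$ is thus contained in $p\cdot[\Sigma^rK_k,Y]=0$.

It remains to show that $\Phi$ preserves $\theta$ up to a unit. For $k=p-2$ this follows from Proposition~\ref{formula}(i). For $k=p-3$, the cells of $Y$ lie in dimensions $0,\dots,q-2$, so $[\Sigma Y,Y]=0$ and $\Phi$ preserves $\mu$. It also preserves $m$. For the unit identifies $\unit/p$ with its symmetric square, a summand of $\unit/p\otimes\unit/p$, and so $m$ is the only commutative unital multiplication on $\unit/p$. Finally, $S^0/p\otimes S^0/p\otimes Y\to\Sigma^2Y$ is a split epimorphism since $p\cdot\id_Y=0$. Now apply Proposition~\ref{formula}(ii).
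\end{proof}

\subsection{Modules which do not lift}\label{sec:nolift}
Modules over a regular ring of characteristic $p$ need not lift to characteristic zero, as Hochster discovered \cite{Hoc}. We need modules on which a high power of the obstruction survives, in as few variables as possible.

\begin{prop}\label{nolift}
Let $1\leqslant k\leqslant p-2$ and $d=2k+2$. Let $Q=\F_p[x_1,\dots,x_d]$, lifted to $\Z[x_1,\dots,x_d]$. There is a $Q$-module $N$ of finite length, supported at the origin, such that $\chi^k\neq0$ in $\Ext_Q^{2k}(N,N)$.
\end{prop}

\begin{proof}
Write $\HH$ for Hochschild homology over $\Z$. For a localizing invariant $\mathcal{E}$ and a $Q$-algebra $Q'$, let $R\Gamma\mathcal{E}(Q')$ be the total fibre of the $d$-cube obtained by inverting subsets of the $x_i$. This is the value of $\mathcal{E}$ on the perfect $Q'$-modules supported at the origin \cite{TT}. Taking the total fibre lowers connectivity by at most $d$.

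Recall that $\THH_*(\F_p)=\F_p[\sigma]$ with $|\sigma|=2$, and that $\HH_*(\F_p)$ is the divided power algebra on the image of $\sigma$ \cite[\S IV.4]{NS}. The Eisenbud operator is induced by the dual generator $\chi\in\HH^2(\F_p)$; see \cite{AS} for a comparison of its constructions. So $\chi^k\cap\sigma^k=\pm k!$. Consider the class
\[s=\sigma^k/(x_1\cdots x_d)\in H^d_{(x)}(\THH_{2k}(Q))=\pi_{-2}R\Gamma\THH(Q).\]
The cap product of its image in Hochschild homology with $\chi^k$ is $\pm k!/(x_1\cdots x_d)\in H^d_{(x)}(Q)$, which is nonzero.

Let $Q[\epsilon]=Q\oplus\Sigma Q$ be the trivial square-zero extension. For a perfect $Q[\epsilon]$-module $N'$ supported at the origin, put $N=N'\otimes_{Q[\epsilon]}Q$. The derivation $\partial/\partial\epsilon$ induces a natural map $\xi\colon N\to\Sigma^2N$, which vanishes if $N'$ is extended from $Q$. The trace of $\chi^k\xi$ defines a homomorphism $\ell$ on $\pi_0R\Gamma K(Q[\epsilon])$. By naturality of traces, $\ell$ is the composite
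\[\pi_0R\Gamma K(Q[\epsilon])\to\pi_0R\Gamma\HH(Q[\epsilon])\xrightarrow{\partial/\partial\epsilon}\pi_{-2}R\Gamma\HH(Q)\xrightarrow{\chi^k}\pi_{-d}R\Gamma\HH(Q).\]
We show that $\ell\neq0$.

For a localization $Q'$ of $Q$, the relative $K$-theory of $Q'[\epsilon]\to Q'$ agrees with the relative $\TC$ \cite{DGM}. We use the weight decomposition of Hesselholt and Madsen, in the form described in \cite{Spe}. The relative $\THH$ splits naturally as $\bigoplus_{j\geqslant1}X_j$ according to the weight in $\epsilon$. Here $X_j$ is $(2j-1)$-connective, Frobenius maps $X_j$ to $X_{pj}^{tC_p}$, and $X_1=\THH(Q')\otimes\Sigma\T_+$, where $\T$ is the circle group. Therefore $\bigoplus_{a\geqslant0}X_{p^a}$ is a cyclotomic summand. It maps to $X_1$, equipped with the zero Frobenius, with $(2p-1)$-connective fibre. Since $\TC$ lowers connectivity by at most one \cite[Lemma 2.5]{CMM} and $d\leqslant2p-2$, the spectrum $R\Gamma\TC$ of this fibre is connective. It follows that
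\[\pi_0R\Gamma K(Q[\epsilon])\to\pi_0R\Gamma\TC(X_1)\]
is surjective.

As $X_1$ is induced, $\TC(X_1)=X_1^{h\T}$, and the composite $X_1^{h\T}\to X_1\to\Sigma^2\THH(Q')$ with the projection to the top cell is an equivalence. In Hochschild homology the top cell is the class $d\epsilon$. So this projection is, up to sign, the contraction with $\partial/\partial\epsilon$, which kills all other weights. Any preimage of $s$ therefore has nonzero image under $\ell$.

Choose $N'$ with $\ell(N')\neq0$, and suppose that the homology of $N$ lies in degrees $[a,b]$ with $a<b$. Then $N'$ is $a$-connective and $\pi_aN'=\pi_aN$. For large $L$, there is a map from a finite sum of copies of $\Sigma^aQ[\epsilon]/(x_1^L,\dots,x_d^L)$ to $N'$ which is surjective on $\pi_a$. Its source is extended from $Q$, so passing to its cofibre does not change $\ell$. It does shorten the interval to $[a+1,b]$. We may thus assume that $N$ is a shifted module. Then $\tr(\chi^k\xi)\neq0$ implies that $\chi^k\neq0$ on $N$.
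\end{proof}

\section{Rigidity in chromatic homotopy theory}

In this section we apply the preceding results to prove our main theorem. Throughout, $n\geqslant1$ and $\C$ is either $L_n\Sp$ or $L_{K(n)}\Sp$.

\begin{thm}\label{main}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $p=2$ or $2p-2<n^2+n$, then $\C$ is rigid.
\item If $p\leqslant3$ or $2p-2\leqslant n^2+n$, then $\C$ is strongly tt-rigid.
\end{enumerate}
\end{thm}

Combining this with Example~\ref{ex:exotic} gives the following.

\begin{cor}
Unless $p$ is odd and $2p-2=n^2+n$, the category $\C$ is rigid if and only if $2p-2\leqslant n^2+n$. At height two it is rigid if and only if $p\leqslant3$. At heights one and three it is tt-rigid if and only if $p\leqslant3$ and $p\leqslant7$, respectively.\qed
\end{cor}

\begin{strat}
Let $\Phi\colon h\C\to h\D$ be a triangulated equivalence, with $\D$ presentable and stable, and put $X=\Phi(\unit)$. There are three steps.
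\begin{enumerate}
\item Define an invariant $c(\Phi)\in\F_p$ which measures the action of $\alpha_1$ on $X$.
\item Show that if $c(\Phi)\neq0$, then $-\otimes X$ induces an equivalence $\C\to\D$.
\item Show that $c(\Phi)\neq0$ under the hypotheses of Theorem~\ref{main}.
\end{enumerate}
\end{strat}

We keep this notation, and let $\Psi=\hom(X,\Phi(-))\colon h\C\to h\Sp$. This is an exact functor with $\pi_*\Psi Y=\pi_*Y$.

\subsection{Operations in Morava $E$-theory}
Let $E=E_n$ be Morava $E$-theory over $\F=\F_{p^n}$, so that $E_*=W(\F)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with $|u|=2$. Let $\m\subset E_0$ be the maximal ideal. To distinguish it from $v_k\in BP_*$, we write $\nu_k$ for the image of $v_k$ in $E_*$. Thus $\nu_k=u_ku^{p^k-1}$ for $k<n$, and $\nu_n=u^{p^n-1}$. As usual $I_k=(p,v_1,\dots,v_{k-1})$.

Let $\G=\mathbb{S}\rtimes\mathrm{Gal}(\F/\F_p)$ be the extended stabilizer group. An element $\lambda$ of the central subgroup $\Z_p^\times$ acts on $E_{2j}$ by $\lambda^j$. The ring $\Lambda_*=[E,E]_*$ is the twisted completed group ring $E_*[[\G]]$ \cite{Hov}. It acts faithfully on $E_*$, because it is the $E_*$-dual of $E_*E$, and $E_*E$ is rationally generated by its two units.

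\begin{lem}\label{invariants}
For $1\leqslant k\leqslant n$, the $\G$-invariants of $E_*/I_k$ in degree $2(p^k-1)$ are $\F_p\nu_k$.
\end{lem}

\begin{proof}
This is clear for $k=n$. For $k<n$ we show by downward induction that the invariants agree with $\F_p[\nu_k]$ in all degrees up to $2(p^k-1)$.

Let $k=n-1$. An element of $\mathbb{S}$ which acts trivially on $E_0/I_k=\F[[u_k]]$ lifts to an automorphism of a formal group whose generic fibre has height $n-1$. Such elements span a $\Z_p$-algebra of rank at most $(n-1)^2$, so they do not form an open subgroup. Hence $\mathbb{S}$ acts on $\F((u_k))$ with infinite image. This field is finite over the closed subfield generated by $\F$ and any nonconstant element, so its only invariants are constants. If $x\neq0$ is invariant of degree $2j$, then $x^{p^k-1}\nu_k^{-j}$ is therefore constant. So $x$ has the degree of $\nu_k^a$, where $a$ is its $u_k$-adic valuation, and $x/\nu_k^a\in\F_p$.

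Let $k<n-1$, and write a nonzero invariant of degree at most $2(p^k-1)$ as $\nu_k^ax$ with $x\notin I_{k+1}$. Then $x$ is invariant. By induction it has degree $0$ and is congruent modulo $I_{k+1}$ to some $c\in\F_p$. If $x-c$ were nonzero, dividing it by a power of $\nu_k$ would give a nonzero invariant of $E_*/I_{k+1}$ of negative degree. So $x=c$.
\end{proof}

\begin{lem}\label{centre}
Every element of $\Lambda_q/p$ which commutes with $\Lambda_0/p$ lies in $\nu_1\F_p[[\Z_p^\times]]$.
\end{lem}

\begin{proof}
We may assume that $n\geqslant2$. Regard the element as a measure $\mu$ on $\G$ with values in $E_q/p$. Commuting with $a\in E_0/p$ means that $\int_V(g(a)-a)\,d\mu(g)=0$ for all clopen $V\subset\G$.

Let $g_0\notin\Z_p^\times$. The universal deformation over $E_0/p$ is generically of height one, so its endomorphism ring is $\Z_p$. Hence $x=g_0(a)-a\neq0$ for some $a$. The $\m$-adic order is a valuation on $E_*/p$. Choose a clopen neighbourhood $V_0$ of $g_0$ on which $g(a)-a$ equals $x$ up to terms of higher order. If $\mu$ were nonzero on $V_0$, we could choose $V\subset V_0$ with $\mu(V)$ of minimal order. The integral over $V$ would then have the nonzero leading term $x\mu(V)$. Therefore $\mu$ is supported on $\Z_p^\times$. Commuting with $\G$ now says that the values of $\mu$ are invariant, and Lemma~\ref{invariants} applies.
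\end{proof}

Apply Section~\ref{sec:even} to $A=\hom(\Phi E,\Phi E)$, for which $\pi_*A=\Lambda_*$. By \eqref{eq:der} the element $v_1+p\tau$ is central modulo $p$. By Lemma~\ref{centre} we may therefore choose $\tau$ so that
\begin{equation}\label{eq:kappa}
v_1+p\tau=\nu_1\kappa\quad\text{with }\kappa\in\Z_p[[\Z_p^\times]],\qquad\text{and hence}\qquad\partial=\tfrac1p[\nu_1\kappa,-].
\end{equation}
For the identity equivalence we can take $\kappa=1$, and we write $\partial_0=\frac1p[\nu_1,-]$. This derivation is left $E_*$-linear, and
\[\partial_0(g)=t(g)g\quad\text{for }g\in\G,\qquad\text{where }t(g)=(\nu_1-g\nu_1)/p.\]
As $\kappa$ is central in $\Lambda_0$, we have $\partial(a)=\partial_0(a)\kappa$ for $a\in\Lambda_0$.

\begin{defn}
The invariant $c(\Phi)\in\F_p$ is the augmentation of $\kappa$, reduced modulo $p$.
\end{defn}

\subsection{Recognizing the standard model}
We write $\Prim$ for the primitives of a $BP_*BP$-comodule, and call a comodule \emph{acyclic} if $\Ext^s(BP_*,-)$ vanishes on it for $s>0$. We use two elementary facts.

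First, every nonzero comodule has a nonzero primitive, since each element generates a bounded below subcomodule. So a map which is injective on primitives is injective. If it is bijective on primitives and its source is acyclic, then it is an isomorphism.

Second, let $T$ be a spectrum with even torsion-free homotopy. Then $BP_*T$ is torsion-free and acyclic with primitives $\pi_*T$. Indeed, the spectra $\overline{BP}^{\otimes s}\otimes T$ have even homotopy, so the cobar complex resolves $\pi_*T$. In particular, $v_1$ acts on $\pi_*T/p=\Prim(BP_*T/p)$, naturally in $T$.

From now on $T=\Psi E$ and $H=BP_*T$. Then $H$ is a module over the ring $BP_*A$, which contains $\tau$ and $\Lambda_*$, and in which $BP_*$ is central. By \eqref{eq:kappa},
\begin{equation}\label{eq:c}
v_1\cdot1=c(\Phi)\,\nu_1\quad\text{in }\pi_*T/p=E_*/p.
\end{equation}

\begin{lem}\label{landweber}
Suppose that $c(\Phi)\neq0$. Then for $1\leqslant k\leqslant n$, the sequence $p,v_1,\dots,v_{k-1}$ is regular on $H$, the comodule $H/I_k$ is acyclic with primitives $E_*/I_k$, and $v_k$ acts on these primitives as $c_k\nu_k$ with $c_k\in\F_p^\times$.
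\end{lem}

\begin{proof}
The case $k=1$ follows from \eqref{eq:c}. Assume the statement for some $k<n$. Then $v_k$ is injective on the primitives of $H/I_k$, hence on $H/I_k$. So $H/I_{k+1}$ is acyclic with primitives $E_*/I_{k+1}$. The action of $v_{k+1}$ on these is $\Lambda_*$-linear. By Lemma~\ref{invariants} it is multiplication by $c_{k+1}\nu_{k+1}$ for some $c_{k+1}\in\F_p$. We suppose that $c_{k+1}=0$ and derive a contradiction.

Recall from \cite[\S4.3]{Rav} that $\eta_R(v_1)=v_1+pt_1$ and
\[\eta_R(v_{k+1})\equiv v_{k+1}+v_kt_1^{p^k}-v_k^pt_1\pmod{I_k}.\]
Since $v_1+p\tau$ is primitive, the coaction on $\tau$ is $1\otimes\tau+t_1\otimes1$. These two terms commute, so
\[w=v_{k+1}+v_k\tau^{p^k}-v_k^p\tau\]
is primitive in $BP_*A/I_k$. Thus $w\cdot1\in E_*/I_k$. It reduces to $c_{k+1}\nu_{k+1}=0$ modulo $I_{k+1}$, so $w\cdot1=\nu_kx$ for some $x$.

For $g\in\G$ we have $[w,g]=v_k\partial^{p^k}(g)-v_k^p\partial(g)$ modulo $I_k$. Apply this to $1$ and cancel $\nu_k$, to get
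\[x-gx\equiv c_k\,\partial^{p^k}(g)\cdot1\pmod{\m}.\]
The strict stabilizer group acts trivially on $E_*/\m$. Modulo $\m$, the function $t=-t_1$ on this group is the standard surjection onto $\F$, up to a unit \cite[\S6.2]{Rav}. Choose a strict $g$ for which $t(g)$ is a unit. Then $\partial^{p^k}(g)\cdot1\equiv0\pmod\m$.

On the other hand, let $J=(p,\nu_1)\Lambda_*$, a two-sided ideal. Modulo $p$, the element $\kappa$ commutes with $E_j$ whenever $q$ divides $j$. So \eqref{eq:kappa} shows that $\partial$ maps these $E_j$, and also $\kappa$, into $J$. In particular $\partial(J)\subset J$. As $\partial(g)=t(g)g\kappa$, induction gives $\partial^l(g)\equiv t(g)^lg\kappa^l$ modulo $J$. Since $n\geqslant2$, it follows that $\partial^l(g)\cdot1\equiv(c(\Phi)t(g))^l\not\equiv0\pmod\m$ for every $l$, a contradiction.
\end{proof}

\begin{lem}\label{thickE}
If $c(\Phi)\neq0$, then $\Psi$ restricts to an autoequivalence of $\Thick(E)\subset h\Sp$.
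\end{lem}

\begin{proof}
We first construct a $K(n)$-equivalence $h\colon T\to E$. By Lemma~\ref{landweber}, $v_n$ acts invertibly on $H/I_n$, and $\Prim(H/I_n)$ is isomorphic to $E_*/\m$ as a graded $K(n)_*$-module. Each nonzero primitive spans a copy of $BP_*/I_n$. So by Landweber exactness, the primitives inject into $K(n)_*\otimes_{BP_*}H/I_n$. We can therefore choose an $E_*$-linear map $E_*T\to E_*/\m$ which is bijective on $\Prim(H/I_n)$.

The sequence $p,\dots,v_{n-1}$ is regular on $E_*T$, so $L_{K(n)}(E\otimes T)$ is a completed free $E$-module \cite[\S8]{HS}. Hence our map is induced by some $h\colon T\to E$. The resulting map $H/I_n\to BP_*E/I_n$ is bijective on primitives, so it is an isomorphism, and $h$ is a $K(n)$-equivalence.

Localizing $\Psi$ now gives a ring endomorphism $\phi$ of $\Lambda_*$. The map $h_*\colon E_*=\pi_*T\to E_*$ satisfies $h_*(ax)=\phi(a)h_*(x)$. It suffices to show that $h_*$ and $\phi$ are bijective.

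Let $I=(p^{a_0},\dots,v_{n-1}^{a_{n-1}})$ be an invariant ideal. Then $h$ induces an isomorphism $H/I\cong BP_*E/I$. Moreover $\pi_*T\to\Prim(H/I)$ is onto, because the successive quotients of $H$ by the generators of $I$ are acyclic. These ideals are cofinal among the open ones, so $h_*$ has dense image.

Fix a degree $j$. There are only finitely many $\Lambda_0$-submodules $L\subset E_j$ of a given finite index, since they contain a fixed power of $\m$ times $E_j$. By density, $L\mapsto h_*^{-1}L$ is an injective self-map of this finite set, hence a bijection. Let $L_{j,r}$ be the intersection of the submodules of index at most $r$. Then $h_*^{-1}L_{j,r}=L_{j,r}$, so $h_*$ induces a bijection of the finite group $E_j/L_{j,r}$. Passing to the limit over $r$ shows that $h_*$ is bijective.

Let $\mathfrak{a}_r\subset\Lambda_0$ be the annihilator of $\bigoplus_{|j|\leqslant r}E_j/L_{j,r}$. Then $\phi^{-1}\mathfrak{a}_r=\mathfrak{a}_r$. So $\phi$ induces an injective, hence bijective, endomorphism of the finite ring $\Lambda_0/\mathfrak{a}_r$. The ideals $\mathfrak{a}_r$ are open, and they intersect in zero since $\Lambda_0$ acts faithfully on $E_*$. By compactness $\Lambda_0=\lim\Lambda_0/\mathfrak{a}_r$. Thus $\phi$ is bijective on $\Lambda_0$, and by periodicity on $\Lambda_*$.
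\end{proof}

\begin{prop}\label{recognition}
If $c(\Phi)\neq0$, then $-\otimes X\colon\Sp\to\D$ induces an equivalence $\C\to\D$.
\end{prop}

\begin{proof}
Suppose first that $\C=L_{K(n)}\Sp$. We use the following results of \cite[\S\S7--8]{HS}. An object of $\C$ is compact if and only if its $E$-cohomology is degreewise finite. The compact objects form the thick subcategory generated by $L_{K(n)}V=L_nV$, for any finite spectrum $V$ of type $n$, and they lie in $\Thick(K(n))\subset\Thick(E)$. Every nonzero object generates $\C$ as a localizing subcategory.

Let $Y=\Phi^{-1}(V\otimes X)$. Then $[Y,Y']=[V,\Psi Y']$ for all $Y'$. Taking $Y'=E$ shows that $Y$ is nonzero and compact. By Lemma~\ref{thickE}, the unit $V\to\Psi Y$ induces a bijection on maps into every object of $\Thick(E)$. So does $V\to L_{K(n)}V$, and both targets lie in $\Thick(E)$. Hence $\Psi Y\simeq L_{K(n)}V$ under $V$.

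Thus $V\otimes X$ is a compact generator of $\D$, and $\hom(V,V)\to\hom(V\otimes X,V\otimes X)$ is a $K(n)$-localization. For any $Z\in\D$, the spectrum $\hom(V\otimes X,Z)=DV\otimes\hom(X,Z)$ is a module over this ring. It is therefore $E(n)$-local, and so $K(n)$-local because $V$ has type $n$. Consequently all mapping spectra of $\D$ are $K(n)$-local, and $-\otimes X$ factors through $\C$. The resulting functor preserves colimits and takes a compact generator, fully faithfully, to a compact generator. So it is an equivalence.

Now let $\C=L_n\Sp$. For $1\leqslant k\leqslant n$, the functor $\Phi$ restricts to an equivalence $\Phi_k$ from $hL_{K(k)}\Sp$ to the homotopy category of a presentable stable subcategory of $\D$. The functor associated with $\Phi_k$ is the restriction of $\Psi$. The spectrum $E_n\otimes E_k$ has even torsion-free homotopy. The images of $v_1$ from its two factors agree modulo $p$, and are nonzero modulo $p$ as it is not $K(1)$-acyclic. Applying \eqref{eq:c} and naturality to $E_n\to E_n\otimes E_k\leftarrow E_k$ gives $c(\Phi_k)=c(\Phi)\neq0$. By the first case, $\Psi$ restricts to an autoequivalence of $hL_{K(k)}\Sp$, and $S^0\to\Psi L_{K(k)}S^0$ is a $K(k)$-localization. The last statement is also clear for $k=0$.

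Let $\mathcal{M}_k\subset\Sp$ be the localizing subcategory generated by $L_kV$ for $V$ finite of type $k$. The functor $\Psi$ preserves coproducts, rational spectra, and the compact objects of each $L_{K(k)}\Sp$. So it preserves each $\mathcal{M}_k$ with $0\leqslant k\leqslant n$. An $E(n)$-local spectrum is a finite extension of its monochromatic layers, which lie in the $\mathcal{M}_k$, and it is $K(k)$-acyclic precisely when its $k$th layer vanishes \cite[\S6]{HS}. Hence $\Psi$ takes values in $E(n)$-local spectra and preserves $K(k)$-equivalences. It follows that $S^0\to\Psi L_nS^0=\hom(X,X)$ is an $E(n)$-localization. As $X$ is a compact generator of $\D$, this proves the claim.
\end{proof}

\subsection{Nonvanishing of the invariant}
Let $e\in\Lambda_0$ be the idempotent which averages over $\mu_{p-1}\subset\Z_p^\times$, and let $P=eE$. Then
\[R_*=[P,P]_*=\bigoplus_jE_{qj}[[\G/\mu_{p-1}]]\]
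satisfies the assumptions of Section~\ref{sec:even}. The derivations defined by $P$ and $\Phi P$ are the restrictions of $\partial_0$ and $\partial$. Put $\psi=1+p\in\Z_p^\times$. Then $t(\psi^a)\equiv a\nu_1\pmod p$.

\begin{prop}\label{nonvanishing}
Suppose that $k=0$, or that $1\leqslant k\leqslant p-2$ and $2k+4\leqslant n^2+n$. Then there is an $\bar R_0$-module $M$ with a finite free resolution of length $2k+1$ such that $\omega_{\partial_0}(M)\neq0$.
\end{prop}

\begin{proof}
For $k=0$ take $M=\bar R_0/(\psi-1)$. The element $\psi-1$ is a central non-zero-divisor in $\bar R_*$, and $\omega_{\partial_0}(M)$ is the class of $\nu_1\neq0$ in $\bar R_q/(\psi-1)$.

Let $k\geqslant1$, so that $p$ is odd and $n\geqslant2$. We approximate $R_0$ by a commutative ring, using a compactness argument in the style of Taylor--Wiles patching. Let $s_1,\dots,s_{n^2-1}$ be a basis of the elements of reduced trace zero in the endomorphism ring of the Honda formal group. For large $r$, the elements $g_j=\exp(p^rs_j)$ and $\psi$ generate an open uniform subgroup $U_r$ of $\G/\mu_{p-1}$. Let $R^r_*=\bigoplus_jE_{qj}[[U_r]]$, and put $y_j=g_j-1$ and $z=\psi-1$. Ordered monomials identify $R^r_0$, as a compact $W(\F)$-module, with
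\[R^\infty_0=W(\F)[[u_1,\dots,u_{n-1},y_1,\dots,y_{n^2-1},z]];\]
see \cite[Chapter 7]{DDMS}. There are $D=n^2+n-1$ variables. Likewise we identify $R^r_q$ with $R_q^\infty=u^{p-1}R^\infty_0$.

As $r\to\infty$, the $g_j$ tend to $1$ in $\G$, and their commutators are increasingly high $p$-power powers in $U_r$. So all commutators of the variables tend to zero. This has three consequences.
\begin{enumerate}[label=(\alph*)]
\item For large $r$, the graded ring associated with the maximal ideal of $\bar R^r_0$ is polynomial in the $D$ variables.
\item The products on $R_0^r$ converge uniformly to that of $R^\infty_0$. The same holds for the bimodule structures on $\bar R^r_q$, since $\psi$ acts trivially on $E_*/p$.
\item Modulo $p$, the derivations $\partial_0$ converge uniformly to $\partial_\infty=\nu_1\psi\,\partial/\partial z$. This uses $\partial_0(g)=t(g)g$ and the continuity of $t$.
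\end{enumerate}

We have $2k+2\leqslant D-1$. Take the module of Proposition~\ref{nolift}, and extend scalars to a power series ring over $\F$ by sending $x_1$ to $u_1^2$ and the other $x_i$ to distinct variables other than $u_1$ and $z$. By flat base change, $u_1\chi^k\neq0$ on the resulting module $N$. Let the remaining variables act as zero. Restriction of scalars shows that $u_1\chi^k$ is still nonzero over $Q'=\bar R^\infty_0/z$. To resolve $N$ over $\bar R_0^\infty=Q'[[z]]$, tensor a resolution over $Q'$ with the Koszul complex of $z$. This gives
\[\Ext^{2k+1}_{Q'[[z]]}(N,N)=\Ext^{2k+1}_{Q'}(N,N)\oplus\Ext^{2k}_{Q'}(N,N),\]
and the second component of $u^{1-p}\omega_{\partial_\infty}(N)$ is $\pm u_1\chi^k$. So $\omega_{\partial_\infty}(N)\neq0$.

By (b), $N$ is an $\bar R^r_0$-module for large $r$. By (a), the residue field has a free resolution over $\bar R^r_0$ whose linear part is the Koszul complex. Fix a composition series of $N$. The horseshoe lemma gives resolutions $F^r$ of $N$ of length $D$, with ranks independent of $r$, which are block triangular with these resolutions on the diagonal. After passing to a subsequence, the augmentations, the lifts $\tilde d$ and the matrices $\tilde\chi$ converge. The limit $F^\infty$ is a complex over $\bar R^\infty_0$ whose diagonal blocks have the Koszul complex as their linear part. So it is a resolution of $N$.

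Since $N$ is finite, (b) and (c) show that the complex $\Hom(F^r,N\otimes\bar R^r_q)$ and the cocycle $\chi^k\partial_0(d)$ eventually coincide with their counterparts for $F^\infty$. We may therefore fix $r$ such that $\omega_{\partial_0}(N)\neq0$ over $\bar R^r_0$.

The self-duality of the Koszul complex gives $\Ext^j(N,\bar R^r_0)=0$ for $j<D$. Hence the map
\[\Ext^{2k+1}(\Omega^aN,\Omega^aN\otimes\bar R^r_q)\to\Ext^{2k+1}(\Omega^{a+1}N,\Omega^{a+1}N\otimes\bar R^r_q)\]
between the groups of successive syzygies is injective for $a+2k+1<D$. It preserves $\omega_{\partial_0}$ up to sign. So $M'=\Omega^{D-2k-1}N$ has a resolution of length $2k+1$, and $\omega_{\partial_0}(M')\neq0$. Finally, $R_*$ is free over $R^r_*$ and contains it as a bimodule summand. Thus $M=M'\otimes_{\bar R^r_0}\bar R_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In case (i), and in case (ii) for $p=2$, take $k=p-2$. In case (ii) for odd $p$, where $\Phi$ is a tt-equivalence, take $k=p-3$. As $n^2+n$ is even, the hypotheses say that either $k=0$ or $2k+4\leqslant n^2+n$. Let $M$ be as in Proposition~\ref{nonvanishing}.

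On $R_0$ we have $\partial=\partial_0(-)\kappa$. So Proposition~\ref{invariance} gives
\[\omega_{\partial_0}(M)\,\kappa=\omega_\partial(M)=\lambda\,\omega_{\partial_0}(M)\]
for some $\lambda\in\F_p^\times$. Here $\kappa$ acts through the local ring $\F_p[[\Z_p^\times/\mu_{p-1}]]$, which is central in $\bar R_*$. As $\omega_{\partial_0}(M)\neq0$, the element $\kappa-\lambda$ is not a unit of this ring. Therefore $c(\Phi)=\lambda\neq0$.

By Proposition~\ref{recognition}, $-\otimes X$ induces an equivalence $\C\to\D$, which proves (i). In case (ii) we have $X\simeq\unit_\D$. Then $-\otimes X\colon\Sp\to\D$ is symmetric monoidal, and hence so is the induced equivalence (compare \cite[\S4.1]{BRW}).
\end{proof}

\end{document}
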